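# Dudeney's round table problem for large $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Dudeney's round table problem for all sufficiently large $n$: the complete graph $K_n$ has a collection of Hamilton cycles in which every path on three vertices appears exactly once. The problem is over a century old. Kobayashi, Kiyasu-Zen'iti and Nakamura settled it for even $n$ in 1993, while for odd $n$ only special cases were known.

More generally, our result extends to paths of any fixed order $t\ge3$ and, for $t=3$, to all regular graphs of degree at least $(1/2+o(1))n$. The proof adapts the degree shifters that Glock, Kühn, Lo and Osthus introduced to construct hypergraph $F$-designs.

## 1. Introduction

### 1.1. Background

A *$t$-path* in a graph $G$ is a path with $t$ vertices, where a path and its reverse are regarded as the same. A *Dudeney set* of $G$ is a collection of Hamilton cycles such that each $3$-path of $G$ lies in exactly one of them. A Dudeney set of $K_n$ tells us how to seat $n$ people at a round table on $\binom{n-1}{2}$ occasions so that nobody has the same two neighbours twice.

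The *round table problem* asks for such a schedule for every $n\ge3$ (see [4, Problem 273]). Dudeney claimed a general method, but did not publish one. A perfect $1$-factorisation of $K_n$ gives a solution, by taking the unions of two factors. Nakamura, Kiyasu-Zen'iti and Ikeno [17] dealt with the case where $n-1$ is a prime power. Heinrich, Kobayashi and Nakamura [10] dealt with $n=p+2$, where $p$ is an odd prime with primitive root $2$.

In 1993, Kobayashi, Kiyasu-Zen'iti and Nakamura [13] settled all even $n$. For odd $n$, Kobayashi, Mutoh, Kiyasu-Zen'iti and Nakamura [14] constructed collections that cover every $3$-path exactly twice. To our knowledge, exact solutions for odd $n$ were known only for small orders and special families.

The existence theorems for designs due to Keevash [12] and to Glock, Kühn, Lo and Osthus [9] concern blocks of bounded size, so they do not apply to Hamilton cycles. Spanning blocks have been handled when the objects to be covered are edges. Examples are the theorem of Kühn and Osthus on Hamilton decompositions [15] and the resolution of the Oberwolfach problem for large $n$ [7]. For unordered $t$-sets in place of $t$-paths, Glock, Joos, Kühn and Osthus [8] found a single closed walk covering everything, and Joos, Kühn and Schülke [11] found approximate decompositions into tight Hamilton cycles.

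### 1.2. Dudeney sets in complete graphs

The case $t=3$ of the following result solves the round table problem for large $n$.

**Theorem 1.1.** *For every $t\ge3$ there is an $n_0$ such that for all $n\ge n_0$, the graph $K_n$ has a collection of Hamilton cycles in which every $t$-path appears exactly once.*

Orienting each cycle in both ways gives $(n-1)(n-2)\cdots(n-t+1)$ cyclic orderings of $[n]$ in which every sequence of $t$ distinct elements occurs consecutively exactly once. We do not compute $n_0$, and our argument says nothing about small odd $n$.

### 1.3. Dudeney sets in graphs of large minimum degree

A vertex of degree $d$ is the middle vertex of $\binom d2$ $3$-paths, and each Hamilton cycle contains one of them. So a Hamiltonian graph with a Dudeney set must be regular. For sufficiently dense graphs there is no other obstruction.

**Theorem 1.2.** *For every $\varepsilon>0$ there is an $n_0$ such that every $d$-regular graph on $n\ge n_0$ vertices with $d\ge(1/2+\varepsilon)n$ has a Dudeney set.*

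Two disjoint cliques of order $n/2$ show that the constant $1/2$ is best possible. In fact, we only need that any two vertices have linearly many common neighbours. So the conclusion also holds, for instance, for large Paley graphs.

### 1.4. Outline of the paper

Both theorems follow from Theorem 3.1, which concerns arbitrary divisible sets of $t$-paths. We think of the Hamilton cycles as colours, and we have two requirements. Each $t$-path must be used once, and each colour must visit each vertex once.

Our starting point is the treatment of divisibility in [9]. There, a sparse family of *degree shifters* is set aside. Each shifter moves degree between prescribed places, a suitable subfamily repairs any discrepancy, and a counting identity takes care of what remains.

We apply this scheme with 'degree' meaning the number of visits of a colour to a vertex. Our shifters move such a visit from one colour to another without changing the set of $t$-paths in use. We arrange them according to a template of Montgomery [16] (Section 7).

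It remains to use up all $t$-paths. As in [9], we enlarge an awkward object to one that can be decomposed. We reserve short cycles called *beads*, each with a private place where it can be inserted if it is not needed. (Private absorbers for a prescribed family also appear in refined absorption [3].)

Chains of beads form two-way *roads*, which we organise as a Beneš network [2] with Valiant's randomised routing [18] (Section 6). The leftover of an approximate decomposition consists of closed trails which may be very long. In Section 8 we cut these into bounded pieces by means of roads, using the familiar fact that a rotation is a product of two reflections.

The approximate decomposition is found in Section 5. It combines a form of the regularity boosting of [9] with random walks, as in [11].

## 2. Notation

### 2.1. Basic terminology

We write $[n]=\{1,\dots,n\}$. A statement with a hierarchy $x\ll y$ holds whenever $x$ is small enough in terms of $y$. The constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $t$ and $\varepsilon$, and a subscript indicates a further dependence. We use the inequalities of Chernoff and McDiarmid and the Lovász local lemma in their standard forms (see [1]).

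A graph on $n$ vertices is *$\varepsilon$-linked* if any two vertices have at least $\varepsilon n$ common neighbours.

### 2.2. Walks and junctions

Throughout, $t\ge3$ and $s:=t-1$. By a *walk* in $G$ we mean a sequence of at least $s$ vertices in which consecutive entries are adjacent and equal entries are at least $t$ positions apart. A *closed walk* is a cyclic sequence of at least $t$ vertices with the same properties.

A walk with $s$ entries is a *junction*, and one with $t$ entries is an *arc*. So arcs are oriented $t$-paths. We write $\bar e$ for the reverse of a junction $e$. Note that $\bar e\ne e$.

The *windows* of a walk are the arcs formed by $t$ consecutive entries, and the walk *covers* the corresponding $t$-paths. A walk goes *from $e$ to $f$* if its first $s$ entries form $e$ and its last $s$ entries form $f$. Juxtaposition denotes concatenation. If one walk ends with the junction with which another begins, we can *glue* them by writing this junction only once. The windows of the result are those of the two walks.

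Let $\mathcal P$ be the set of all $t$-paths of $G$. We regard $\mathcal A\subseteq\mathcal P$ also as a set of arcs closed under reversal, but $|\mathcal A|$ counts $t$-paths.

- $\mathcal A$ is *$\theta$-bounded* if for every junction $e$ it contains at most $\theta n$ arcs of the form $ey$.
- A function $w$ on arcs is a *circulation* if $\sum_y w(ey)=\sum_y w(ye)$ for every junction $e$.
- $\mathcal A$ is *balanced* if its indicator function is a circulation.

**Fact 2.1.** *If the $t$-paths covered by a closed walk are distinct, then they form a balanced set. A vertex that occurs $j$ times in the walk lies in exactly $tj$ of them.*

A *link* from $e$ to $f$ is a formal object which may also be traversed backwards, as a link from $\bar f$ to $\bar e$. Its *boundary* is $\varphi(e)-\varphi(f)$, where $\varphi(e):=\mathbf 1_e-\mathbf 1_{\bar e}$. This does not depend on the direction of traversal. Each $t$-path is a link, and a set of $t$-paths is balanced exactly when its boundaries sum to zero.

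**Fact 2.2.** *A finite family of links whose boundaries sum to zero can be oriented and partitioned into closed trails.*

**Proof.** Start with any link, from $e_0$ say, and follow unused links. If we have reached $e\neq e_0$, then the boundaries of the unused links sum to $\varphi(e)-\varphi(e_0)$. This is positive at $e$, so we can continue. On returning to $e_0$, remove the trail and repeat. $\square$

## 3. Decompositions of sets of paths

A *Hamilton decomposition* of $\mathcal A\subseteq\mathcal P$ is a collection of Hamilton cycles of $G$ which cover each member of $\mathcal A$ exactly once and cover no other $t$-path. We call $\mathcal A$ *divisible* if it is balanced and all vertices lie in the same number of its members. By Fact 2.1, divisibility is necessary for a Hamilton decomposition.

**Theorem 3.1 (Main decomposition theorem).** *Let $t\ge3$ and $1/n\ll\beta\ll\varepsilon,1/t$. Let $G$ be an $\varepsilon$-linked graph on $n$ vertices. If $\mathcal A\subseteq\mathcal P$ is divisible and $\mathcal P\setminus\mathcal A$ is $\beta$-bounded, then $\mathcal A$ has a Hamilton decomposition.*

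In this situation, put $N:=|\mathcal A|/n$. Every vertex lies in $tN$ members of $\mathcal A$, and $N$ is an integer by Facts 2.1 and 2.2. Greedy counting gives
$$(\varepsilon n/2)^s/2\le N\le n^s. \tag{3.1}$$

For the rest of the paper, $G$ is an $\varepsilon$-linked graph on $n$ vertices and $\mathcal C$ is a set of $N$ *colours*, where $N$ satisfies (3.1). We fix $\lfloor N/2\rfloor$ disjoint pairs of colours and call them *couples*.

A *cell* is a pair $(c,x)\in\mathcal C\times V(G)$. A walk of colour $c$ that contains $x$ *occupies* this cell. A set of cells is *$\theta$-bounded* if each colour appears in at most $\theta n$ of them and each vertex in at most $\theta N$. For a set $\Gamma$ of cells, $\Gamma(x)$ denotes the set of those with vertex $x$.

## 4. Tools

### 4.1. Selecting options

Suppose we have finitely many *tasks*. Each task has a finite probability space of *options*, and each option uses some *resources*. The *load* of a resource is the sum, over all tasks, of the probability that the random option uses it. The following is a standard consequence of the local lemma.

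**Lemma 4.1.** *Suppose that each option uses at most $k$ resources, and that each resource $r$ has load at most $M_r/(8k)$, where $M_r\in\mathbb N$. Then one can select an option for each task so that each $r$ is used at most $M_r$ times.*

**Proof.** Choose the options independently. For each resource $r$ that it uses, a task also draws a uniformly random ticket from $\{r\}\times[M_r]$. Let $B_{ij}$ be the event that the distinct tasks $i$ and $j$ hold a common ticket.

The expected number of holders of any ticket is at most $1/(8k)$, so $\sum_j\mathbb P(B_{ij})\le1/8$ for each $i$. The event $B_{ij}$ is independent of the family of all events that involve neither $i$ nor $j$. The other events have total probability at most $1/4$. Hence the local lemma, with weights $2\mathbb P(B_{ij})$, shows that we can avoid all $B_{ij}$. $\square$

We always have $k=O(1)$, and we use two kinds of resources.

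- An *exclusive* resource has small load and is used at most once.
- A *counter* may have any load $\lambda$ and is used $O(\lambda+1)$ times.

Whenever $t$-paths or cells are exclusive resources of load at most $\theta$, we tacitly add some counters. For each junction $e$ there is one that is used by the options covering some $ey$. For each colour and each vertex there is one that is used by the options taking a cell that contains it. Thus *the selected options use $O(\theta)$-bounded sets of $t$-paths and cells.*

### 4.2. Random extensions

We often extend some fixed vertices by a bounded number of new *free* vertices.

**Fact 4.2.** *Let $1/n\ll\theta\ll\varepsilon,1/t$. Consider $O(1)$ sequences made of fixed vertices and $f=O(1)$ free vertices, in which every window begins or ends with a free vertex. Suppose that $\Omega(n^f)$ choices of distinct free vertices turn these sequences into walks.*

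*If we forbid $O(\theta n)$ vertices and an $O(\theta)$-bounded set of $t$-paths, then $\Omega(n^f)$ choices remain. In a uniformly random remaining choice, any $j$ free vertices take prescribed values with probability $O(n^{-j})$.*

Indeed, only $O(\theta n^f)$ choices are excluded. This is the distribution that we mean when we choose free vertices *at random*.

A *connector* from $e$ to $f$ is a walk $eSf$, where $S$ consists of $s$ free vertices. Since $G$ is $\varepsilon$-linked, Fact 4.2 applies to connectors.

**Fact 4.3.** *Consider a weighted family of random walks of the forms $eS$ and $eSf$, where $e,f$ are fixed junctions and $S$ consists of $s$ random free vertices. Suppose that each junction plays the role of $e$ or $f$ in walks of total weight at most $\lambda n$. Then each $t$-path is covered with total expected weight $O(\lambda)$.*

**Proof.** A window in a given position consists of $i\le s$ entries of one fixed junction and $t-i$ free vertices. A given arc agrees with at most $n^{s-i}$ junctions in these entries. So it receives weight $O(n^{s-i}\cdot\lambda n\cdot n^{i-t})=O(\lambda)$. $\square$

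### 4.3. Matchings

We need the following two results. The first is the case $\delta=1/2$ of [5, Theorem 1.2].

**Theorem 4.4 (Ehard, Glock and Joos).** *Let $r\ge2$ and $\xi:=1/(100r^2)$, and let $\Delta$ be sufficiently large. Let $H$ be an $r$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1/2}$ and at most $\exp(\Delta^{\xi^2})$ edges. Consider at most $\exp(\Delta^{\xi^2})$ functions $\omega\colon E(H)\to\mathbb R_{\ge0}$, each with $\omega(E(H))\ge\Delta^{3/2}\max\omega$. Then $H$ has a matching $M$ with $\omega(M)=(1\pm\Delta^{-\xi})\,\omega(E(H))/\Delta$ for all these $\omega$.*

**Lemma 4.5 (Montgomery [16, Lemma 10.7]).** *There is an absolute constant $D$ such that for all large $k$ there is a bipartite graph with maximum degree at most $D$ and the following property. Its classes are $X$ and $Y_0\cup Z_0$, where $|X|=3k$ and $|Y_0|=|Z_0|=2k$. For every $Z'\subseteq Z_0$ of size $k$, there is a perfect matching between $X$ and $Y_0\cup Z'$.*

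Given $0\le b,r\le k$, we may delete $k-b$ vertices of $Z_0$ and move $k-r$ others into $Y_0$. We call the result a *$(k,b,r)$-template*. It has $3k$ *tokens* (the vertices of $X$), $3k-r$ *mandatory* nodes and $b+r$ *flexible* nodes. The tokens can be matched perfectly to the mandatory nodes together with any $r$ flexible nodes.

## 5. Approximate decompositions

In this section we find an approximate decomposition of whatever remains after the absorbers have been set aside. It is essential that the error $\gamma$ can be much smaller than the density $\eta$ of the absorbers.

**Lemma 5.1 (Nibble lemma).** *Let $1/n\ll\gamma\ll\eta\ll\varepsilon,1/t$. Let $\mathcal A'\subseteq\mathcal P$ be balanced, with $\mathcal P\setminus\mathcal A'$ being $\eta$-bounded. Let $\Gamma$ be an $\eta$-bounded set of cells, and put*
$$V_c:=\{x:(c,x)\notin\Gamma\},\qquad N_x:=N-|\Gamma(x)|.$$
*Suppose that each vertex $x$ lies in exactly $tN_x$ members of $\mathcal A'$. Then there is a family of coloured paths, each on at least $t$ vertices, such that:*

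1. *the paths of colour $c$ are disjoint and lie in $V_c$, and there are at most $\gamma n$ of them;*
2. *the paths cover distinct members of $\mathcal A'$, and the uncovered members form a $\gamma$-bounded set;*
3. *the unoccupied cells outside $\Gamma$ form a $\gamma$-bounded set;*
4. *for each junction $e$, at most $\gamma n$ of the paths can be oriented to begin with $e$.*

We first solve a fractional version exactly. Let $\mathcal A_c$ be the set of arcs of $\mathcal A'$ inside $V_c$.

**Lemma 5.2 (Boost lemma).** *Under the assumptions of Lemma 5.1, there are circulations $w_c$ supported on $\mathcal A_c$ such that:*

- (B1) *$w_c(a)=(1\pm O(\eta))/(2N)$ for all $a\in\mathcal A_c$;*
- (B2) *$\sum_c w_c(a)=1/2$ for every arc $a\in\mathcal A'$;*
- (B3) *$\sum_{a\ni x}w_c(a)=t$ for all $x\in V_c$.*

**Proof.** Start with $w_c=1/(2N)$ on $\mathcal A_c$. We make three corrections, each of which changes every value by $O(\eta/N)$. To *add* a walk with weight $\lambda$ means to increase the value on each of its windows by $\lambda$. For a random walk we add the expectation. All walks below have their windows in $\mathcal A'$.

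*Step 1: making $w_c$ a circulation.* For a junction $e$ inside $V_c$, put $\delta(e):=\sum_yw_c(ey)-\sum_yw_c(ye)$. Since $\mathcal A'$ is balanced, $|\delta(e)|\le\eta n/N$. Also $\sum_e\delta(e)=0$.

Let $\sigma$ be the sum of the positive values of $\delta$. Whenever $\delta(e)<0<\delta(f)$, add a random connector from $e$ to $f$ inside $V_c$, with weight $|\delta(e)|\delta(f)/\sigma$. This makes $w_c$ a circulation, and Fact 4.3 bounds the change.

*Step 2: achieving* (B2). For arcs $a\in\mathcal A'$, put $\zeta(a):=1/2-\sum_cw_c(a)$. This is a circulation, and $|\zeta(a)|=O(\eta)$. Put $\zeta(e):=\sum_y\zeta(ey)=\sum_y\zeta(ye)$.

For an arc $a$ from $e$ to $f$, define a random closed walk $K_a$ as follows. Choose a uniformly random junction $h$. Then glue a random connector from $h$ to $e$, the arc $a$, and a random connector from $f$ to $h$. For a junction $e$, define $K_e$ in the same way, with $f=e$ and without $a$.

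Identify walks with the indicator functions of their windows, counted with multiplicity. There are functions $I_e,J_e$ such that
$$\mathbb EK_a=I_e+\mathbf 1_a+J_f,\qquad \mathbb EK_e=I_e+J_e.$$
Hence $\sum_a\zeta(a)\,\mathbb EK_a-\sum_e\zeta(e)\,\mathbb EK_e=\zeta$.

Each outcome of $K_a$ or $K_e$ lies inside $V_c$ for at least $N/2$ colours $c$. Share its signed weight equally among these colours. Now (B2) holds, and the $w_c$ are still circulations. The connectors with a given end have total absolute weight $O(\eta n)$. So by Fact 4.3, each value changes by $O(\eta/N)$.

*Step 3: achieving* (B3). For $x\in V_c$, put $\zeta(c,x):=1-\frac1t\sum_{a\ni x}w_c(a)$. Exactly $2tN_x$ arcs of $\mathcal A'$ contain $x$, and $O(\eta N)$ of them are not in $\mathcal A_c$. Thus $|\zeta(c,x)|=O(\eta)$. By (B2),
$$\sum_{c:\,x\in V_c}\zeta(c,x)=0.$$

Consider $x$ and an ordered pair of colours $c,c'$ with $x\in V_c\cap V_{c'}$. Choose junctions $u,v$ of free vertices in $V_c\cap V_{c'}$ at random so that both $uxv$ and $uv$ are paths. Fact 4.2 applies, since $x$ lies in $\Omega(n^2)$ triangles. With $\lambda:=\zeta(c,x)/N_x$, add $\lambda\,\mathbb E(uxv-uv)$ to $w_c$ and subtract it from $w_{c'}$.

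Both paths go from $u$ to $v$, so we still have circulations, and (B2) is preserved. The vertex $x$ lies in $t$ windows of $uxv$. Every other vertex lies in equally many windows of $uxv$ and of $uv$. So, after doing this for all $x,c,c'$, the sum $\sum_{a\ni x}w_c(a)$ has increased by
$$\frac t{N_x}\sum_{c':\,x\in V_{c'}}\big(\zeta(c,x)-\zeta(c',x)\big)=t\zeta(c,x).$$
This gives (B3).

For fixed $c$ and $x$, the total absolute weight involved is $O(\eta)$. An arc $a$ is a window of $uxv$ or $uv$ with probability $O(n^{-s})$ if $x\in a$, and $O(n^{-t})$ otherwise. Summing over $x$ shows that $w_c(a)$ changes by $O(\eta/N)$. $\square$

**Proof of Lemma 5.1.** Let $L:=\lceil2t/\gamma\rceil$ and $w_c(e):=\sum_yw_c(ey)$. Consider a walk with $L$ entries whose windows $a_1,\dots,a_{L-s}$ lie in $\mathcal A_c$, where $a_i$ begins with the junction $e_i$. In colour $c$, give it the weight
$$\frac{w_c(a_1)}L\prod_{i=2}^{L-s}\frac{w_c(a_i)}{w_c(e_i)}.$$

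Since $w_c$ is a circulation, this describes a stationary Markov chain. So the walks whose $i$th window is $a$ have total weight $w_c(a)/L$. Also, the $w_c$-weight of the arcs having $x$ in a given position does not depend on the position, and thus equals $1$ by (B3). So the walks whose $j$th entry is $x\in V_c$ have total weight $1/L$.

By (B1), all forward and backward transition probabilities are $O(1/n)$. Hence the walks with a repeated vertex contribute only an $O_L(1/n)$ proportion of these weights. Discard them.

Define a $(2L-s)$-uniform hypergraph with an edge for each colour $c$ and each remaining unoriented path $P$. This edge consists of the cells that $P$ occupies in colour $c$ and the $t$-paths that $P$ covers. Its weight $\psi(c,P)$ is the sum of the weights of the two orientations, so $\psi(c,P)=O_L(n^{1-L})$.

All weighted degrees are at most $1$, using (B2) for the $t$-paths. All weighted codegrees are $O_L(1/n)$. Indeed, two cells fix the colour and two vertices of $P$. A cell and a $t$-path fix the colour and at least $t$ vertices. Two $t$-paths fix at least $t+1$ vertices.

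Let $d(e)\ge\varepsilon n/2$ be the number of arcs $ey$ in $\mathcal A'$. Up to a factor $1-o(1)$, the following sets of edges have the stated weights.

| Edges | Weight |
|---|---|
| those of colour $c$ | $\lvert V_c\rvert/L$ |
| those whose path contains $x$ | $N_x$ |
| those whose path covers some $ey$ | $(1-s/L)\,d(e)$ |
| those whose path can be oriented to begin with $e$ | $d(e)/L$ |

Keep each edge independently with probability $n^{1/2}\psi(c,P)$. By Chernoff's bound, there is an outcome with maximum degree at most $\Delta:=(1+n^{-1/5})n^{1/2}$ and codegrees at most $n^{1/5}$, in which each set in the table has size $(1\pm o(1))n^{1/2}$ times its weight.

Apply Theorem 4.4 to the indicator functions of these sets. The resulting matching meets each set in $1\pm o(1)$ times its weight. This gives 1–4. $\square$

## 6. Roads

A *bead* is a cycle $eSfS'$ of length $4s$, divided into four junctions. Its *ends* are $e$ and $f$, and its *halves* are $eSf$ and $fS'e$.

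A *road* from $e$ to $f$ is a sequence of distinct beads $B_1,\dots,B_k$ together with junctions $e=e_0,\dots,e_k=f$, such that $B_i$ has ends $e_{i-1},e_i$. Gluing the halves gives a *forward lane* from $e$ to $f$ and a *backward lane* from $f$ to $e$. Together the lanes cover precisely the $t$-paths of the beads. The *interior* of a lane consists of all its entries except the first $s$ and the last $s$.

**Lemma 6.1 (Road lemma).** *Let $1/n\ll\rho\ll\varepsilon,1/t$, and suppose that $\mathcal P\setminus\mathcal A$ is $\rho$-bounded. There is a set $\mathcal B$ of beads which cover distinct members of $\mathcal A$, and these members form an $O(\rho)$-bounded set. Moreover, for all junctions $e,f$ there is a random road from $e$ to $f$ with beads in $\mathcal B$, such that:*

- (R1) *the interior of each lane consists of $\ell:=(4s+3)s$ distinct vertices;*
- (R2) *each vertex lies in the interior of a lane with probability $O_\rho(1/n)$;*
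- (R3) *for any list of pairs $(e,f)$ in which each junction appears at most $\theta n$ times, each bead lies in an expected number $O_\rho(\theta)$ of the corresponding roads.*

**Proof.** Let $m:=\lfloor\rho n\rfloor$ and $m':=\lfloor\rho^tn\rfloor$. Using a random partition, split $V(G)$ into $4s+3$ classes, in each of which any two vertices of $G$ have $\Omega(n)$ common neighbours.

*The network.* Take layers $0,\dots,2s$, each consisting of *nodes* labelled by $[m]^s$. For $j\in[s]$, join a node in layer $j-1$ to a node in layer $j$ if their labels agree outside coordinate $j$. Join layers $2s-j+1$ and $2s-j$ by the same rule.

The edges between consecutive layers form disjoint copies of $K_{m,m}$, which we call *blocks*. From each node in layer $0$ or $2s$ there is a unique path of length $s$ to each node in layer $s$.

Give each layer its own class of vertices. We apply Lemma 4.1 to assign to each node a junction in this class, the options being uniformly distributed. The pairs (block, vertex) are exclusive resources, of load $O(\rho)$. Each junction is a counter, of load $O(1)$. So the nodes of a block receive disjoint junctions, and each junction is assigned to $O(1)$ nodes. In particular, a uniformly random node of a layer contains a given vertex with probability at most $1/m$.

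*Entry edges.* For each junction $e$, we choose $m'$ *entry edges* from $e$ to layer $0$, and $m'$ to layer $2s$. An option is a uniformly random node of the layer which is disjoint from $e$. It uses the exclusive resources $(e,x)$ for the vertices $x$ of the node. These have load $O(m'/m)=O(\rho)$. Each node is a counter, of load $O(n^sm'/m^s)=O(\rho n)$.

By Lemma 4.1, we can ensure that the entry edges at $e$ lead to disjoint junctions, and that each node receives $O(\rho n)$ entry edges. Altogether, each junction is an end of $O(\rho n)$ network edges and entry edges.

*Beads.* There are $2s+2$ kinds of edges: two kinds of entry edges, and one kind for each pair of consecutive layers. Give each kind one of the remaining classes. For each edge, with ends $e,f$ say, choose a bead $eSfS'$ with $S,S'$ at random in the corresponding class and with all windows in $\mathcal A$.

The $t$-paths are exclusive, and have load $O(\rho)$ by Fact 4.3. The bead also uses the exclusive resources $(e,x)$ and $(f,x)$ for $x\in S\cup S'$, which have load $O(\rho)$. Lemma 4.1 now gives $\mathcal B$.

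*Random roads.* Given $e$ and $f$, choose independently and uniformly an entry edge from $e$ to layer $0$, an entry edge from $f$ to layer $2s$, and a node in layer $s$. Complete these to a road by the unique paths. Then (R1) holds, because the $4s+3$ junctions in the interior of a lane lie in different classes.

Seen from either end, the road is a random walk up to layer $s$. Each step is uniform among at least $m'$ edges. At most one of these has a given vertex $x$ in its next node, and at most one has $x$ in $S\cup S'$. This proves (R2).

For (R3), an entry edge is used an expected number of at most $\theta n/m'=O_\rho(\theta)$ times. So each node in layer $0$ or $2s$ is used an expected number of $O_\rho(\theta n)$ times. Each step averages these numbers over a block, so the same bound holds in all layers. Dividing by $m$ gives the bound for the network edges. $\square$

The lanes will run through reserved cells. For a set $R$ of cells, write $R_c:=\{x:(c,x)\in R\}$.

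**Lemma 6.2.** *In the setting of Lemma 6.1, there is a $2\rho$-bounded set $R$ of cells such that:*

- (R4) *every vertex has at least $\varepsilon\rho n/2$ neighbours in each $R_c$;*
- (R5) *every set of at most $5s$ vertices lies in $R_c\cap R_{c'}$ for $\Omega_\rho(N)$ couples $\{c,c'\}$;*
- (R6) *for all junctions $e,f$ and distinct colours $c,c'$, with probability at least $\rho^{2\ell}/2$ the random road from $e$ to $f$ has its forward interior in $R_c$ and its backward interior in $R_{c'}$.*

**Proof.** Include each cell independently with probability $\rho$. Boundedness, (R4) and (R5) follow from Chernoff's bound. The probability in (R6) is a function of $2n$ independent variables. Its mean is $\rho^{2\ell}$ by (R1), and each variable changes it by $O_\rho(1/n)$ by (R2). McDiarmid's inequality and a union bound finish the proof. $\square$

## 7. Absorbers

We use two gadgets. Ports allow us to insert cycles, and shifters allow us to move vertices between colours.

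### 7.1. Ports

Let $e,f$ be disjoint junctions and let $c,c'$ be distinct colours. A *port* with ends $e,f$ and colours $c,c'$ consists of a path $ev$ in colour $c$ and a path $fv$ in colour $c'$. Here $v$ is a junction disjoint from $e$ and $f$.

Suppose that $P$ is a walk from $e$ to $f$ and $Q$ is a walk from $f$ to $e$. We *fill* the port with $P$ and $Q$ by replacing $ev$ with $Pv$ and $fv$ with $Qv$. In each colour, the first and last junctions stay the same. The old windows are all retained, and the new windows are exactly those of $P$ and $Q$.

We use ports in two ways.

- The port *of a bead* $eSfS'$ is intended to be filled with the halves of the bead. Its *private cells* are those in $\{c\}\times(S\cup f)$ and $\{c'\}\times(S'\cup e)$.
- A *spare port* has the colours of a couple. Its *private cells* are those in $\{c\}\times f$ and $\{c'\}\times e$.

### 7.2. Shifters

An *$x$-shifter* for $d$ distinct colours consists of paths $P_1,\dots,P_d$ that cover distinct $t$-paths and all go from the same junction $u$ to the same junction $v$. We require that there is a set $T\not\ni x$, containing the vertices of $u$ and $v$, with
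$$V(P_1)=T\cup\{x\},\qquad V(P_2)=\dots=V(P_d)=T.$$
The occurrence of $x$ on $P_1$ is the *root*. A *setting* of the shifter is a bijection between the paths and the colours. Changing the setting moves the root to another colour. It affects neither the other occupied cells nor the covered $t$-paths.

Let $D$ be as in Lemma 4.5. For $d\le D$ we use the following construction. Take free vertices $a_i,b_i$ for $i\in\mathbb Z_{3D}$, and junctions $u,v$ of further free vertices. For $j\in[d]$, let
$$T_j:=a_j\,b_{3j}\,a_{j+1}\,b_{3j+1}\cdots a_{j+3D-1}\,b_{3j+3D-1}.$$
Put $P_j:=uT_jv$, except that in $P_1$ we insert $x$ after $a_1$.

An edge $a_ib_{i'}$ of $T_j$ satisfies $i'-i\in\{2j-1,2j\}$, so the $T_j$ are edge-disjoint. Their first vertices are distinct, and so are their last vertices. Every window of $P_j$ contains $x$, or contains an edge of $T_j$, or equals $ua_j$ or $b_{3j-1}v$. Hence the covered $t$-paths are distinct.

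The required edges among the free vertices form a bipartite graph of bounded order, say with $f$ vertices. The neighbourhood of $x$ spans $\Omega(n^2)$ edges, so it contains $\Omega(n^f)$ copies of this graph by supersaturation [6]. Thus Fact 4.2 applies to shifters.

### 7.3. The Absorbing lemma

A *key* is simply a coloured path on $2s$ vertices. It marks a place where we will later cut a closed walk.

**Lemma 7.1 (Absorbing lemma).** *Let $\mathcal A$ and $\mathcal B$ be as in Lemma 6.1, and let $R$ be a $2\rho$-bounded set of cells. There are closed walks $W_c$, one in each colour $c$, and disjoint sets of cells $F,Y,Z$ with $R\subseteq Z$, such that the following hold.*

- (A1) *The $W_c$ and the beads cover distinct members of $\mathcal A$. These form an $O(\rho)$-bounded set, and $F\cup Y\cup Z$ is $O(\rho)$-bounded.*
- (A2) *Each $W_c$ consists of pieces joined by connectors. Each piece is a key or a path of a port or shifter. The entries other than roots occupy each cell of $F$ once, and occupy no other cell.*
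- (A3) *Each colour has one key, and each junction is a subpath of $O(1)$ keys.*
- (A4) *Each bead has its own port. Each couple has $\lfloor\rho n\rfloor$ spare ports, and each junction is an end of $O(\rho n)$ spare ports. The private cells of all ports are distinct and form $Z\setminus R$.*
- (A5) *If $x$ lies in $b_x$ beads, then there are $|Y(x)|+|Z(x)|-b_x$ $x$-shifters. For every $Z'\subseteq Z(x)$ of size $|Z(x)|-b_x$, they can be set so that their roots occupy each cell of $Y(x)\cup Z'$ once.*

**Proof.** We apply Lemma 4.1 four times, with cells and $t$-paths as exclusive resources. Each time we forbid the cells of $R$, the $t$-paths outside $\mathcal A$ or on beads, and everything taken earlier. These forbidden sets remain $O(\rho)$-bounded.

*Step 1: ends and colours of ports.* For each bead $eSfS'$, choose distinct colours $c,c'$ at random. Take the private cells, as well as the cells in $\{c\}\times e$ and $\{c'\}\times f$. For each spare port, of the couple $\{c,c'\}$ say, choose disjoint junctions $e,f$ at random and take the cells in $\{c,c'\}\times(e\cup f)$.

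The $t$-paths of the beads form an $O(\rho)$-bounded set, so $b_x=O(\rho N)$. Hence all cells have load $O(\rho)$. For each junction we add a counter, of load $O(\rho n)$, for the spare ports that have it as an end.

Let $Z$ consist of $R$ and the private cells. Each bead containing $x$ has exactly one private cell with vertex $x$. So $r_x:=|Z(x)|-b_x$ is nonnegative.

*Step 2: templates.* Fix an integer $k=O(\rho N)$ which is at least $\rho N$ and at least every $b_x$ and $r_x$. For each $x$, choose $3k-r_x$ further cells $(c,x)$, with $c$ random. The loads are $O(\rho)$. Let $Y$ be the set of these cells.

For each $x$, take a $(k,b_x,r_x)$-template with mandatory nodes $Y(x)$ and flexible nodes $Z(x)$. For each token we will construct an $x$-shifter whose colours are those of the neighbours of the token. This gives (A5).

*Step 3: pieces.* Choose at random the junction $v$ of every port, the free vertices of every shifter, and a key in every colour. A gadget takes the $t$-paths that it covers, and the cells formed by its colours and its free vertices.

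Each colour is involved in $O(\rho n)$ gadgets, so cells have load $O(\rho)$. Next consider a $t$-path.

- Ports contribute $O(\rho)$ to its load, by Fact 4.3.
- Windows containing a root contribute $O(kn^{-s})=O(\rho)$.
- The other windows of shifters and keys contribute $O((kn+N)n^{-t})=O(\rho)$.

For each junction we add a counter, of load $O(1)$, for the keys that contain it. This gives (A3).

*Step 4: connectors.* Set the shifters arbitrarily. In each colour, order the pieces cyclically, and choose a random connector from the end of each piece to the beginning of the next.

Each piece has a window, and the windows of the pieces are distinct and form an $O(\rho)$-bounded set. So each junction is an end of $O(\rho n)$ connectors. By Fact 4.3, the $t$-paths have load $O(\rho)$. So do the cells, since each colour has $O(\rho n)$ pieces.

This gives the $W_c$. Let $F$ be the set of cells taken that lie outside $Y\cup Z$. $\square$

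Note that $W_c$ may contain the same vertex several times as a root. This will be resolved when we choose the final settings.

## 8. Proof of the main theorems

### 8.1. Main decomposition theorem

**Proof of Theorem 3.1.** Put $\rho:=\beta$, and choose $\gamma,\eta$ with
$$1/n\ll\gamma\ll\rho\ll\eta\ll\varepsilon,1/t.$$
Apply Lemmas 6.1, 6.2 and 7.1.

**Step 1: the approximate decomposition.** Let $\mathcal A'$ consist of the members of $\mathcal A$ which are covered neither by a bead nor by some $W_c$. This set is balanced by Fact 2.1. Let $\Gamma:=F\cup Y\cup Z$.

By (A2) and (A5), a vertex $x$ occurs $|F(x)|+|Y(x)|+|Z(x)|-b_x$ times in the $W_c$. It also lies on $b_x$ beads. So it lies in exactly $t(N-|\Gamma(x)|)$ members of $\mathcal A'$. Hence we can apply Lemma 5.1. We call the resulting paths *segments*.

Cut each $W_c$ in the middle of its key. This gives one more segment of colour $c$, and it uncovers the $s$ windows of the key. Let $\mathcal L$ be the set of members of $\mathcal A$ now covered by no bead or segment. By (A3), $\mathcal L$ is $2\gamma$-bounded.

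For each cell $(c,x)\notin\Gamma$ that is still unoccupied, choose a junction $xy_2\dots y_s$ with all $y_i\in R_c$. By (R4) there are $\Omega_\rho(n^{s-1})$ options, which we take with the uniform distribution. The cells $(c,y_i)$ are exclusive, of load $O_\rho(\gamma)$. Each junction is a counter, of load $O_\rho(\gamma n)$. Apply Lemma 4.1, and regard the selected junctions as further segments.

From now on, a cell of $R$ that has been selected is called *booked*. The booked cells will always form an $O_\rho(\gamma)$-bounded set.

Ignoring roots, each cell outside $Y\cup Z$ is now occupied exactly once. Each colour has $O(\gamma n)$ segments, and each junction is an end of $O_\rho(\gamma n)$ segments. Moreover,

> $(*)$ each end of a segment of colour $c$ contains a vertex outside $R_c$.

**Step 2: closed trails.** In each colour, orient the segments and order them cyclically. If one segment ends with $e$ and the next begins with $f$, we call $(e,f)$ a *gap* of this colour. Here $e$ and $f$ are disjoint. For each gap $(e,f)$, introduce a *return link* from $f$ to $e$.

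The boundaries of the $t$-paths of a segment add up to the boundary of a link from its first to its last junction. Since segments and gaps alternate, the segments have the same total boundary as the return links. As $\mathcal A$ and the beads are balanced, the boundaries of the return links and of the members of $\mathcal L$ sum to zero.

By Fact 2.2, these links can be partitioned into closed trails. If a return link is traversed backwards, then we replace its gap $(e,f)$ by $(\bar f,\bar e)$. This is harmless, since a walk across the latter can be reversed.

In the notation below we refer to one trail, but all choices are made for all trails at once. Let the trail have junctions $u_i$ for $i\in\mathbb Z_q$, where link $i$ goes from $u_i$ to $u_{i+1}$. No link goes from a junction to itself, so $q\ge2$. Each junction occurs $O_\rho(\gamma n)$ times in the trails altogether.

We choose a further junction $h_j$ for each $j\in\mathbb Z_q$, subject to the following condition for each $i$:

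> the junctions $h_j$ with $j\in\{i,-i,i+1\}$ are disjoint from each other and from $u_i\cup u_{i+1}$.

To do this, let $h_j$ be a uniformly random junction that avoids $u_i\cup u_{i+1}$ for $i\in\{j,-j,j-1\}$. It uses the exclusive resources $(i,x)$ for these $i$ and all $x\in h_j$. These have load $O(1/n)$. Each junction is a counter, of load $O_\rho(\gamma n)$. So Lemma 4.1 applies.

Put
$$U_i:=u_i\cup u_{i+1}\cup h_i\cup h_{-i}\cup h_{i+1}.$$
There are $O_\rho(\gamma n^t)$ links in total, and each vertex lies in $O_\rho(\gamma N)$ of the sets $U_i$.

**Step 3: assigning spare ports.** By (R5), for each link $i$ there are $\Omega_\rho(N)$ couples $\{c,c'\}$ such that all cells in $\{c,c'\}\times U_i$ lie in $R$ and are not booked. An option for $i$ is a uniformly random spare port of such a couple. It uses the port and these cells as exclusive resources, and both kinds have load $O_\rho(\gamma)$. It also uses a counter for each end of the port. These have load $O_\rho(\gamma n)$ by (A4).

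Apply Lemma 4.1 and book the selected cells. Let the port of link $i$ have ends $g_i,g_i'$ and colours $c_i,c_i'$. Each colour belongs to $O_\rho(\gamma n)$ selected ports. Also, distinct links whose sets $U_i$ intersect have received different couples.

We will fill this port with the walks
$$P_i:\quad g_i\rightsquigarrow u_i\to u_{i+1}\rightsquigarrow h_{i+1}\rightsquigarrow g_i'\qquad\text{in colour }c_i,$$
$$Q_i:\quad g_i'\rightsquigarrow h_{i+1}\rightsquigarrow h_{-i}\rightsquigarrow h_i\rightsquigarrow u_i\rightsquigarrow g_i\qquad\text{in colour }c_i'.$$
Here each $\rightsquigarrow$ stands for a lane. A step between two junctions $h_j$ with the same index is omitted. The step $u_i\to u_{i+1}$ is link $i$ itself if this belongs to $\mathcal L$, and is a lane otherwise. We also need a lane across each gap.

**Step 4: choosing the roads.** The required lanes come in opposite pairs, as follows.

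| Road from | to | Forward lane in | Backward lane in |
|---|---|---|---|
| $g_i$ | $u_i$ | $P_i$ | $Q_i$ |
| $h_{i+1}$ | $g_i'$ | $P_i$ | $Q_i$ |
| $u_i$ | $h_i$ | $P_{i-1}$ | $Q_i$ |
| $h_{-i}$ | $h_i$ (if $-i\ne i$) | $Q_i$ | $Q_{-i}$ |
| $h_{i+1}$ | $h_{-i}$ (if $i+1\ne-i$) | $Q_i$ | $Q_{-i-1}$ |
| $u_i$ | $u_{i+1}$ (if $i$ is a return link) | $P_i$ | the gap of link $i$ |

In the fourth row, $i$ and $-i$ describe the same road, which we request only once. The same goes for $i$ and $-i-1$ in the fifth row. With this convention, every required lane appears exactly once.

The two lanes of each road have different colours. This is clear in the first two rows. In the next three rows, they belong to distinct links whose sets $U_i$ intersect. In the last row it follows from $(*)$, as $u_i\subseteq R_{c_i}$.

Consider a requested road whose lanes have colours $c,c'$. Take the random road of Lemma 6.1, conditioned on the interiors of its lanes occupying only unbooked cells of $R$ in these colours. By (R6) and (R2), this event has probability at least $\rho^{2\ell}/2-O_\rho(\gamma)=\Omega_\rho(1)$. The road uses its beads and these cells as exclusive resources.

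Each junction is an end of $O_\rho(\gamma n)$ requested roads, so beads have load $O_\rho(\gamma)$ by (R3). Each colour has $O_\rho(\gamma n)$ lanes, so cells have load $O_\rho(\gamma)$ by (R2). By Lemma 4.1, we can select all roads at once.

**Step 5: absorption.** Glue the lanes into the gaps, and fill the selected spare ports with the walks $P_i,Q_i$. Fill the port of every bead that lies on no selected road with the halves of that bead.

Each colour now consists of a single closed walk, and *these walks cover each member of $\mathcal A$ exactly once*. Indeed, the $t$-paths of the segments are retained, each member of $\mathcal L$ lies in one $P_i$, and each bead is covered either by two lanes or in its own port.

Consider the entries other than roots. They occupy each cell outside $Y\cup Z$ exactly once, and no cell of $Y$. They occupy each cell of $Z$ at most once, since all new entries lie in private cells or in cells of $R$ that were selected exclusively.

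Fix a vertex $x$, and let $z_x$ be the number of cells of $Z(x)$ that these entries occupy. Since $x$ lies in $tN$ members of $\mathcal A$, Fact 2.1 shows that it occurs $N$ times in total. Counting the roots by (A5), we obtain
$$N=\big(N-|Y(x)|-|Z(x)|\big)+z_x+\big(|Y(x)|+|Z(x)|-b_x\big).$$
Hence $z_x=b_x$. So exactly $|Z(x)|-b_x$ cells of $Z(x)$ are left. By (A5), we can set the $x$-shifters so that their roots occupy precisely these cells and those of $Y(x)$.

Do this for every $x$. The covered $t$-paths do not change, and every cell is now occupied exactly once. Thus the closed walks form a Hamilton decomposition of $\mathcal A$. $\square$

### 8.2. Proofs of Theorems 1.1 and 1.2

**Proof of Theorem 1.1.** For large $n$, the graph $K_n$ is $1/2$-linked. The set $\mathcal P$ of all its $t$-paths is divisible by symmetry. Apply Theorem 3.1 with $\mathcal A=\mathcal P$. $\square$

**Proof of Theorem 1.2.** Any two vertices have at least $2d-n\ge2\varepsilon n$ common neighbours. Let $t=3$. Each junction extends to an arc in $d-1$ ways at either end, so $\mathcal P$ is balanced. Each vertex lies in $3\binom d2$ members of $\mathcal P$. So $\mathcal P$ is divisible, and Theorem 3.1 applies. $\square$
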